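# The syzygy bundles of a general branched cover are balanced

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bujokas and Patel that all syzygy bundles of a general degree $d$ cover of $\mathbb P^1$ of large genus are balanced. A genus polynomial in $d$ suffices, and the result holds for the bundle attached to every non-hook partition of $d$. Over an arbitrary base curve, we determine which collections of these bundles occur, up to a large twist.

## 1. Introduction

We work over $\mathbb C$. Fix $d\ge4$ and put $D=d(d-1)$. Let $f:C\to Y$ be a simply branched degree $d$ cover of smooth connected projective curves. If $f$ has $2m$ branch points, we call $m$ its *weight*. For $Y=\mathbb P^1$ and $C$ of genus $g$, we have $m=g+d-1$.

Let $E=(f_*\mathcal O_C/\mathcal O_Y)^\vee$ be the Tschirnhausen bundle. The curve $C$ embeds in $\mathbb PE$. Its relative minimal resolution is built from *syzygy bundles* $N_1,\dots,N_{d-3}$ and $N_{d-2}=\det E$ on $Y$ [Sch, CE]. A bundle on $\mathbb P^1$ is *balanced* if the degrees of its line bundle summands differ by at most one.

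**Conjecture** (Bujokas–Patel [BP]). *For $g\gg d$, all syzygy bundles of a general degree $d$, genus $g$ cover of $\mathbb P^1$ are balanced.*

These bundles belong to a larger family. Let $\pi:X\to Y$ be the $S_d$-cover associated with $f$. For a partition $\lambda$ of $d$, let $V_\lambda$ be the irreducible representation and $\lambda'$ the conjugate partition. Put
$$E_\lambda=\big((\pi_*\mathcal O_X\otimes V_\lambda)^{S_d}\big)^\vee .$$
This bundle has rank $r_\lambda=\dim V_\lambda$ and degree $ms_\lambda$, where $s_\lambda$ is the dimension of the $(-1)$-eigenspace of a transposition. Castryck, Vermeulen and Zhao [CVZ, Proposition 2, Theorem 3] proved that, over $\mathbb P^1$,
$$E_{(d-i,1^i)}\cong\textstyle\bigwedge^iE,\qquad E_{(d-i-1,2,1^{i-1})}\cong N_i\quad(1\le i\le d-3).\tag{1}$$
The first formula holds for all hooks. They asked when $E_\lambda$ is balanced for a general cover.

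### Previous results

- The general $E$ is balanced [Bal].
- Bujokas and Patel proved their conjecture for $N_1$ when $g\ge(d-1)(d-3)$, and for all $N_i$ when $g\equiv1\pmod d$. Balancedness can fail in small genus [BP, BH1]. To my knowledge the conjecture was open for every $d\ge6$.
- Landesman and Litt [LL] proved that *consecutive* degrees in the splitting of the general $E_\lambda$ differ by at most one.
- Over any $Y$, Deopurkar and Patel [DP1] proved that every bundle of rank $d-1$ is a Tschirnhausen bundle up to twist. When $g(Y)\ge2$, the Tschirnhausen bundle of a general primitive cover is stable [DP1, CLV].

### New results

**Theorem A.** *There is an absolute constant $C_0$ with the following property. If $\lambda$ is not a hook and*
$$g\ge\min\big(C_0d^{20},\ 2d^4r_\lambda^2\big),$$
*then $E_\lambda$ is balanced for a general degree $d$, genus $g$ cover of $\mathbb P^1$. In particular, the Bujokas–Patel conjecture holds for $g\ge C_0d^{20}$.*

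Together with (1) and [Bal], this determines the general splitting type of every $E_\lambda$ for $g\ge C_0d^{20}$. The hook bundle $\bigwedge^iE$ is unbalanced exactly when $2\le i\le d-3$ and $g\not\equiv0,\pm1\pmod{d-1}$. The exponent $20$ has not been optimized.

The second theorem describes all the $E_\lambda$ together. Let $A=\mathbb C[S_d]$. For a transposition $\tau$ and $t\in\mathbb C^*$, put
$$P_\tau=\tfrac12(1-\tau),\qquad t^{P_\tau}=1+(t-1)P_\tau,\qquad P=P_{(12)},\qquad \zeta=\sum_\tau 2P_\tau .$$
We call the elements $t^{P_\tau}$ *gates*. They generate a connected reductive group $G\subset A^\times$.

Every cover has a principal $G$-bundle $\mathcal P_\pi$ whose associated vector bundles are the $E_\lambda^\vee$ (§2). A $G$-bundle $\mathcal P$ has a degree in $\pi_1(G)$, and we write $[P]$ for the class of the loop $t^P$. Fix $y\in Y$ with local coordinate $z$. Let $\mathcal P(n)$ be the modification of $\mathcal P$ at $y$ by the central cocharacter $z^{n\zeta}$. This twists each associated bundle $E_\lambda^\vee$ by a line bundle.

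**Theorem B.** *Let $\mathcal P$ be any $G$-bundle of degree $m[P]$ on $Y$. For all $n\gg0$, there is a simply branched cover of weight $m+nD$ with monodromy $S_d$ such that $\mathcal P_\pi\cong\mathcal P(n)$. It can be chosen so that the Kodaira–Spencer map from the tangent space of the Hurwitz space to $H^1(Y,\operatorname{ad}\mathcal P)$ is surjective.*

**Corollary C.**

1. *Let $\Lambda$ consist of $(d-1,1)$ and one member of each pair $\lambda\ne\lambda'$ of non-hooks. For $\lambda\in\Lambda$, let $F_\lambda$ be any bundle on $Y$ of rank $r_\lambda$ with $\deg F_\lambda\equiv ms_\lambda\pmod{r_\lambda}$. For $n\gg0$, some cover of weight $m+nD$ has $\mathbb PE_\lambda\cong\mathbb PF_\lambda$ for all $\lambda\in\Lambda$ simultaneously.*
2. *Let $Y=\mathbb P^1$, $g\equiv1\pmod d$, $g\gg0$ and $1\le i\le d-3$. Some cover has $N_i$ and $N_{d-2-i}$ unbalanced and all other $N_j$ balanced.*
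3. *Let $g(Y)\ge2$ and $m\gg0$. For a general cover of weight $m$ with monodromy $S_d$, every $E_\lambda$ and every syzygy bundle is stable.*

For $g\equiv1\pmod d$, the locus where $N_i$ is unbalanced is the $i$th *syzygy divisor* of [DP2]. Part 2 shows that for $d\ge6$ and large $g$ these divisors do not all have the same support. This confirms the expectation of Deopurkar and Patel and disproves Conjecture 1 of Bopp and Hoff [BH2], which was based on computations with $g\le19$.

### Method

Two colliding branch points with monodromy $\tau$ modify $E_\lambda^\vee$ along the subspace $V_\lambda^\tau$. The difficulty is that there are only finitely many such subspaces. We use the Knizhnik–Zamolodchikov (KZ) equation to build clusters of $2D$ branch points that merely twist every $E_\lambda$, but move a modification placed at their centre. Nested clusters move it by an arbitrary element of $G$, and a theorem of Marin shows that $G$ is large. Chains of degenerations and transverse directrices already appear in [BP].

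## 2. The structure group

Let $*$ be the linear anti-involution of $A$ given by $\sigma^*=\operatorname{sgn}(\sigma)\sigma^{-1}$, and put $\{x\}=x-x^*$. The action of $x^*$ on $V_\lambda$ is the transpose of the action of $x$ on $V_{\lambda'}$.

If $\lambda=\lambda'$, then $*$ is the adjoint for a nondegenerate bilinear form on $V_\lambda$. Let $b$ be the number of diagonal boxes of $\lambda$. The form is symmetric if $(d-b)/2$ is even, and alternating otherwise [Mar, §4]. Write $\mathfrak{osp}(V_\lambda)$ for its Lie algebra.

**Marin's theorem** [Mar, Proposition 1, Théorème A]. *The Lie subalgebra of $A$ generated by the transpositions is reductive, with centre spanned by their sum. Its derived algebra $\mathfrak s$ maps isomorphically onto*
$$\mathfrak{sl}(V_{(d-1,1)})\times\prod_{\{\lambda\ne\lambda'\}}\mathfrak{sl}(V_\lambda)\times\prod_{\lambda=\lambda'}\mathfrak{osp}(V_\lambda).$$
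*The products run over non-hooks, with one factor for each conjugate pair. The hook representations factor through the first factor.*

The group $G$ is generated by one-dimensional tori, so it is closed and connected. Its Lie algebra $\mathfrak g$ is generated by the $P_\tau$. Thus $\mathfrak g=\mathfrak s\oplus\mathbb C\zeta$. The element $\zeta$ acts on $V_\lambda$ by the integer $Ds_\lambda/r_\lambda$, which is positive unless $\lambda=(d)$. Hence $G$ is reductive. It contains $S_d$, because $(-1)^{P_\tau}=\tau$. We write $\mathfrak s_\lambda$ for the image of $\mathfrak s$ in $\operatorname{End}V_\lambda$.

All elements of $\mathfrak s$ are $*$-skew. By Marin's theorem, $\mathfrak s$ contains every skew element that kills the hook representations and is traceless on each $V_\lambda$. In particular,
$$x\text{ is nilpotent and kills all hook representations}\ \Longrightarrow\ \{x\}\in\mathfrak s.\tag{2}$$

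In the constructions below, a *cover* of a Riemann surface means an $S_d$-cover $\pi$, possibly disconnected, whose nontrivial inertia groups are generated by transpositions. Its quotient by $S_{d-1}$ is a simply branched degree $d$ cover. This quotient has monodromy $S_d$ exactly when the $S_d$-cover is connected.

A *frame* is a holomorphic $G$-valued function $F$ on the cover minus its ramification points, satisfying two conditions:

- $F(\sigma x)=\sigma F(x)$ for $\sigma\in S_d$.
- At a ramification point with inertia $\tau$ and local coordinate $w$, the function $w^{-P_\tau}F$ extends holomorphically with values in $G$.

Frames exist locally: choose $w$ with $w\circ\tau=-w$ and take $w^{P_\tau}$. Two frames differ by right multiplication by a holomorphic $G$-valued function on the base. They are therefore the sections of a principal $G$-bundle $\mathcal P_\pi$.

The equivariant holomorphic maps to $V_\lambda$ are exactly the maps $Fv$ with $v$ holomorphic on the base. So the bundle associated with $V_\lambda$ is $E_\lambda^\vee$.

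## 3. Building covers from loops

Choose finitely many coordinate discs $\Delta_j\subset Y$ with disjoint closures, and smaller concentric closed discs $\Delta_j'$. Put $R_j=\Delta_j\setminus\Delta'_j$ and $Y_0=Y\setminus\bigcup\Delta_j'$.

Let $\gamma_j:R_j\to G$ be holomorphic with relatively compact image. These maps define a $G$-bundle $\mathcal P(\gamma)$ whose sections are tuples $(f_0,f_j)$ with $f_0=\gamma_jf_j$. Its *degree* is the sum of the classes of the $\gamma_j$ in $\pi_1(G)$. Every $G$-bundle has such a presentation with one disc. The bundles of a given degree form a smooth irreducible algebraic stack.

**Lemma 3.1.** *Let $H$ be a space of bounded holomorphic cocycles $(\xi_j:R_j\to\mathfrak g)$ mapping isomorphically to $H^1(\operatorname{ad}\mathcal P(\gamma))$. Every $\tilde\gamma$ uniformly close to $\gamma$ can be written*
$$\tilde\gamma_j=v\,\gamma_j\,e^{\xi_j}u_j^{-1},$$
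*with $v:Y_0\to G$ and $u_j:\Delta_j\to G$ holomorphic and $\xi\in H$. The triple $(v,u,\xi)$ depends holomorphically on $\tilde\gamma$ in the supremum norm and equals $(1,1,0)$ at $\gamma$.*

*Proof.* The derivative of the right side is
$$(\dot v,\dot u,\xi)\mapsto\big(\operatorname{Ad}(\gamma_j^{-1})\dot v+\xi_j-\dot u_j\big)_j .$$
It is surjective on holomorphic cochains by the choice of $H$. A cochain with bounded coboundary is bounded, because $\dot u_j$ is bounded near the inner circle of $R_j$ and $\dot v$ is bounded near the outer circle. So the derivative is also surjective on the Banach spaces of bounded cochains. Its kernel is finite-dimensional, and the implicit function theorem applies. ∎

In particular $\mathcal P(\tilde\gamma)$ is a small deformation of $\mathcal P(\gamma)$, so semicontinuity applies to it.

**Definition.** A holomorphic map $\gamma:\mathbb C^*\to G$ is *attainable with weight $m$* if, for every $\varepsilon>0$, there are a cover of $\mathbb C$ with $2m$ branch points, a section $s$ of it over $|z|>\varepsilon$, and a frame $F$ over $\mathbb C$ such that
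$$\|F\circ s-\gamma\|<\varepsilon\quad\text{on}\quad\varepsilon<|z|<1/\varepsilon .$$

Attainability with a given weight is preserved by locally uniform limits. The constant $1$ is attainable with weight $0$. For $k\ge1$, the loop $z^{kP_\tau}$ is attainable with weight $k$. To see this, induce the double cover $w^2=z^{2k}-\delta$ from $\langle\tau\rangle$ to $S_d$, use the frame $w^{P_\tau}$, and let $\delta\to0$.

**Lemma 3.2.** *Suppose each $\gamma_j$ is attainable with weight $m_j$. Then there are $\tilde\gamma$ arbitrarily close to $\gamma$ such that $\mathcal P(\tilde\gamma)=\mathcal P_\pi$ for a cover $\pi:X\to Y$ of weight $\sum m_j$.*

*Suppose also that each $\gamma_j$ is a polynomial map to $A$, and that one of them is $z^{k\zeta}$ with $k\ge1$. Then $X$ is connected once $\tilde\gamma$ is close enough to $\gamma$.*

*Proof.* Use the sections $s_j$ to glue approximating covers of the $\Delta_j$ to the trivial cover of $Y_0$. The frame bundle of the result has transition functions $\tilde\gamma_j=F_j\circ s_j$.

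Under the extra hypothesis, let $p$ be the centre of the disc carrying $z^{k\zeta}$. For $\lambda\ne(d)$, the bundle associated with $\mathcal P(\gamma)$ and $V_\lambda$ is a subsheaf of $V_\lambda\otimes\mathcal O_Y(-p)$, so it has no sections. By semicontinuity, $H^0(X,\mathcal O_X)$ contains no nontrivial representation of $S_d$. Hence $X$ is connected. ∎

## 4. Moving a modification with the KZ equation

For $\tau=(ij)$ with $i<j$, let $\alpha_\tau=x_i-x_j$. Call $x\in\mathbb C^d$ *regular* if no $\alpha_\tau$ vanishes at $x$.

The KZ equation is known to have polynomial solutions at positive integer coupling; see [FV]. Part (b) below is a form of the freeness of vector-valued quasi-invariants [BCh]. We include a proof of what we need.

**Proposition 4.1.** *There is a polynomial map $\Phi:\mathbb C^d\to A$, invertible at regular points, with the following properties.*

*(a) $\Phi(tx)=t^\zeta\Phi(x)$.*

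*(b) Near a point where $\alpha_\tau$ is the only vanishing root, $\alpha_\tau^{-2P_\tau}\Phi$ is holomorphic and invertible.*

*(c) For regular $a,b$, the element $T(a,b)=\Phi(a)\Phi(b)^{-1}$ lies in $G$.*

*(d) Fix a regular $x_0$ and put $B=\Phi(x_0)$. Every $Bt^{P_\tau}B^{-1}$ is a limit of products of two elements $T(a,b)$. In particular $B$ normalizes $G$.*

*Proof.* Consider the flat, $S_d$-equivariant system
$$d\Phi=\kappa\,\Phi\sum_\tau2P_\tau\,d\log\alpha_\tau .$$
Normalize a solution to be $1$ at a base point. Continuation along a braid $\beta$ lying over $\sigma\in S_d$ gives $\Phi(\sigma x)\sigma=\rho_\kappa(\beta)\Phi(x)$. The monodromy $\rho_\kappa$ is holomorphic in $\kappa$, and $\rho_0(\beta)=\sigma$.

For generic $\kappa$, a braid generator acts by a conjugate of $\tau e^{2\pi i\kappa P_\tau}$. So for all $\kappa$, the monodromy factors through the Hecke algebra with relation $(T-1)(T+q)=0$, where $q=e^{2\pi i\kappa}$ (see [BMR]).

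For $\kappa\notin\mathbb Q$ this algebra is semisimple, and its irreducible characters on braids are Laurent polynomials in $q$ [GP]. Some decomposition of the character of $\rho_\kappa$ on $V_\lambda$ occurs for uncountably many $\kappa$. By analyticity, the resulting character identity holds for all $\kappa$. Thus $\rho_1$ and $\rho_0$ are representations of $S_d$ with the same character on each $V_\lambda$, so they are conjugate in $A^\times$.

Take $\kappa=1$. After left multiplication by a constant, $\Phi$ is single-valued and satisfies
$$\Phi(\sigma x)=\sigma\Phi(x)\sigma^{-1}.\tag{3}$$
Contracting the equation with the Euler vector field gives (a).

For (b), restrict to a line perpendicular to the hyperplane $\alpha_\tau=0$, with coordinate $\alpha=\alpha_\tau$. For $u\in A$, the function $\phi=u\Phi$ satisfies
$$\phi'=\phi\,\big(2P_\tau/\alpha+O(1)\big).$$
It is single-valued and the singularity is regular, so it is meromorphic. If $\phi\neq0$, its leading term $\phi_0\alpha^k$ satisfies $k\phi_0=2\phi_0P_\tau$. Hence either $k=0$ and $\phi_0\tau=\phi_0$, or $k=2$ and $\phi_0\tau=-\phi_0$.

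For $u=P_\tau$, equation (3) gives $\phi(-\alpha)=-\phi(\alpha)\tau$, which forces $k=2$. So $\Phi$ and $\alpha_\tau^{-2P_\tau}\Phi$ are holomorphic. The latter is invertible, since taking traces in the equation shows that $\det(\Phi|V_\lambda)$ is a nonzero multiple of $\prod_\tau\alpha_\tau^{2s_\lambda}$. This proves (b). By Hartogs' theorem and (a), $\Phi$ is polynomial.

For (c), consider the map $x\mapsto\Phi(x)^{-1}G$ to $A^\times/G$. The target is affine because $G$ is reductive. By (b) and Hartogs' theorem, the map extends to $\mathbb C^d$. By (a) it is invariant under scaling, so it is constant.

For (d), choose $x_1$ at which only $\alpha_\tau$ vanishes, and a vector $v$ with $\alpha_\tau(v)=1$. Put $b=x_1+\varepsilon v$ and $a=x_1+t\varepsilon v$. As a function of $t$, the element $Z=\Phi(b)^{-1}\Phi(a)$ satisfies
$$Z'=Z\big(2P_\tau/t+O(\varepsilon)\big),\qquad Z(1)=1 .$$
Therefore $T(x_0,b)T(a,x_0)=BZB^{-1}$ tends to $Bt^{2P_\tau}B^{-1}$ as $\varepsilon\to0$. ∎

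Let $\nu$ be $k\zeta$ or $\pm(P+k\zeta)$, with $k$ an integer. The eigenvalues of $\operatorname{ad}\nu$ on $A$ lie in $\{0,\pm1\}$. So for a holomorphic $G$-valued germ $u$,
$$u(0)=1\ \Longrightarrow\ z^{-\nu}u(z)z^\nu\text{ is holomorphic and $G$-valued at }0.\tag{4}$$

The next lemma is the main geometric step.

**Lemma 4.2.** *Let $h\in G$, and let $\nu=k\zeta$ or $\nu=P+k\zeta$. If $hz^\nu$ is attainable with weight $m$, then for all regular $a,b$ the loop $T(a,b)\,h\,z^{\nu+\zeta}$ is attainable with weight $m+D$.*

*Proof.* By taking limits, we may assume that the nonzero points $p_\tau=-\alpha_\tau(b)/\alpha_\tau(a)$ are distinct. The function
$$\Psi(z)=\Phi(az+b)\Phi(b)^{-1}hz^\nu$$
is $G$-valued away from $0$ and the $p_\tau$.

Near each of these points, $\Psi=\gamma_jk_j$ with $k_j$ holomorphic and $G$-valued. At $0$ we take $\gamma_j=hz^\nu$, by (4). At $p_\tau$ we take $\gamma_j=(z-p_\tau)^{2P_\tau}$, by Proposition 4.1(b). These loops are attainable, with total weight $m+2\binom d2=m+D$.

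Fix disjoint discs around these points. Glue approximating covers, with frames $F_j$ and sections $s_j$, to the trivial cover outside. The cocycle $\Psi^{-1}(F_j\circ s_j)k_j$ is as close to $1$ as we wish. Since $H^1(\mathbb P^1,\mathcal O)=0$, Lemma 3.1 writes it as $vu_j^{-1}$ with $v$ uniformly close to $1$. Then $\Psi v$ and the $F_jk_ju_j$ glue to a frame over $\mathbb C$.

Pull back by $z\mapsto z/\varepsilon$ and multiply the frame on the right by $\varepsilon^{\nu+\zeta}$. The new cover has a section outside a disc of radius $O(\varepsilon)$. Along this section the frame equals
$$\Phi(az+\varepsilon b)\Phi(b)^{-1}hz^\nu\cdot\varepsilon^{-\nu}v(z/\varepsilon)\varepsilon^{\nu}.$$
The first factor tends to $T(a,b)hz^{\nu+\zeta}$ as $\varepsilon\to0$. For each fixed $\varepsilon$, the second factor can be made arbitrarily close to $1$. ∎

**Remark 4.3.** The proof works with parameters. Let $h,a,b$ vary holomorphically over a compact polydisc, so small that $0$ and the $p_\tau$ stay inside fixed disjoint inner discs. Suppose the approximations to $hz^\nu$ are uniform and holomorphic in the parameter. Then the same is true of the new approximations, by the holomorphic dependence in Lemma 3.1.

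Starting from the loops $1$ and $z^P$, Lemma 4.2 and Proposition 4.1(d) give the following.

**Corollary 4.4.** *For $k\ge0$, the loop $z^{k\zeta}$ is attainable with weight $kD$. If $h$ is a product of $L$ gates, then $BhB^{-1}z^{P+2L\zeta}$ is attainable with weight $1+2LD$.*

## 5. Transversality with few gates

In this section $\lambda$ is a non-hook and $V=V_\lambda$. All implied constants are absolute.

**Proposition 5.1.** *There is an integer $L\ge1$ with $L\le r_\lambda^2$ and $L=O(d^{16})$ such that:*

*(a) If $\lambda\ne\lambda'$ and $U,W\subset V$ are subspaces, then some product $h$ of $L$ gates satisfies $hU\cap W=0$ or $hU+W=V$.*

*(b) If $\lambda=\lambda'$ and $U\subset V$ is Lagrangian, then some product $h$ of $L$ gates satisfies $hU\cap U=0$.*

Since $1$ is a gate, shorter products are allowed.

### 5.1. The bound $r_\lambda^2$

We first rule out a parity obstruction, using standard facts about cores and quotients of partitions [JK].

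**Lemma 5.2.** *If $\lambda=\lambda'$ is a non-hook and its form is symmetric, then $4\mid r_\lambda$.*

*Proof.* Let $a_1,\dots,a_b$ be the arm lengths of the diagonal boxes. Their sum $(d-b)/2$ is even.

Pair the entries of a standard tableau as $(d-1,d),(d-3,d-2),\dots$. Swap the first pair whose boxes are not adjacent, if there is one. This is an involution commuting with transposition. It can send a tableau to its transpose only if $d-b=2$, which is excluded. Hence $r_\lambda/2\equiv t/2\pmod2$, where $t$ counts the fixed tableaux, that is, the standard domino tableaux.

Suppose $t/2$ is odd. Then the $2$-core has at most one box. The $2$-quotient has the form $(\beta,\beta')$, and $t=\binom{2k}{k}r_\beta^2$ with $k=|\beta|$. So $k$ is a power of $2$ and $r_\beta$ is odd. The character of $\beta$ is then odd on a $k$-cycle, so $\beta$ is a hook.

Now place beads at the integers $\lambda_j-j$ and consider the even runner, which represents $\beta$ or $\beta'$. Its nonnegative beads are the even $a_i$. Its negative gaps are the numbers $-a_i-1$ with $a_i$ odd. The condition on the core says that
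$$\#\{a_i\text{ even}\}-\#\{a_i\text{ odd}\}\in\{0,1\}.$$
The number of odd $a_i$ is even. If it is zero, then $\lambda$ is a hook. If it is at least two, then two gaps lie below two beads, so $\beta$ is not a hook. Both cases are contradictions. ∎

In case (b) of the proposition, set $W=U$. For $h\in G$ put
$$K=hU\cap W,\qquad Q=V/(hU+W).$$
Apply the Schur complement formula to the map $hU\to V/W$. It gives the following fact.

$(\dagger)$ *If $\gamma(\varepsilon)=1+\varepsilon^NX+O(\varepsilon^{N+1})$, then for small $\varepsilon\ne0$, replacing $h$ by $\gamma(\varepsilon)h$ lowers $\dim K$ and $\dim Q$ by at least the rank of $X:K\to Q$.*

Call $h$ *critical* if every $X\in\mathfrak s_\lambda$ induces the zero map $K\to Q$. We claim that a critical $h$ satisfies the conclusion of the proposition.

In case (a), $\mathfrak s_\lambda=\mathfrak{sl}(V)$, so $K=0$ or $Q=0$.

In case (b), both eigenspaces of a transposition are Lagrangian, so $G$ acts by similitudes and $Q=K^\vee$. If the form is alternating, $\mathfrak s_\lambda$ induces all symmetric forms on $K$, so $K=0$. If the form is symmetric, $\mathfrak s_\lambda$ induces all alternating forms on $K$, so $\dim K\le1$. Since $G$ is connected, $\dim K\equiv\dim U\pmod2$. Lemma 5.2 then gives $K=0$.

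It therefore suffices to find a short critical product. Consider the closure in $GL(V)$ of a family $t_1^{P_{\tau_1}}\cdots t_k^{P_{\tau_k}}$. Unless it is the whole image of $G$, some further factor increases its dimension. So some family with $k\le r_\lambda^2$ is dense. A general member minimizes $\dim K$ over $G$, and is critical by $(\dagger)$.

This bound already suffices for the conjecture. The rest of this section proves the polynomial bound, for which we may assume $d\ge10$.

### 5.2. The cost of an infinitesimal motion

The *cost* of $X\in\mathfrak g$ is the least $k$ for which there is an identity
$$t_1(\varepsilon)^{P_{\tau_1}}\cdots t_k(\varepsilon)^{P_{\tau_k}}=1+\varepsilon^NX+O(\varepsilon^{N+1}),$$
with $N\ge1$ and the $t_j$ holomorphic and nonzero near $0$.

Reparametrizing $\varepsilon$ and taking products and group commutators gives these rules:

- Cost is subadditive and unchanged by nonzero scalars.
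- $\operatorname{cost}[X,X']\le2\operatorname{cost}X+2\operatorname{cost}X'$.
- Conjugation by a product of $k$ gates adds at most $2k$.

**Lemma 5.3.** *Let $K\subset V$ be a subspace, $V\to Q$ a quotient, and $\delta=\min(\dim K,\dim Q)$. Suppose some element of $\mathfrak s_\lambda$ induces a nonzero map $K\to Q$. Then some $X\in\mathfrak g$ of cost $O(d^8)$ induces a map of rank at least $\delta/(122d^6)$.*

Given the lemma, $(\dagger)$ shows that $O(d^8)$ further gates multiply $\delta$ by at most $1-1/(122d^6)$, unless $h$ is critical. Since $\delta\le d!$, we reach a critical $h$ in $O(d^8)$ steps. This proves Proposition 5.1, so it remains to prove the lemma.

The partition $\lambda$ contains some $\theta\in\{(3,2),(2,2,1)\}$. Put $n=d-5$ and consider $S_n\times S_5\subset S_d$. Let $e_{ij}$, for $1\le i,j\le5$, be matrix units of the block $\operatorname{End}V_\theta\subset\mathbb C[S_5]$, and put $e_i=e_{ii}$. Since $\theta\ne\theta'$, we have $e_{ij}e_{kl}^*=e_{kl}^*e_{ij}=0$. The $e_{ij}$ kill every hook representation of any larger symmetric group.

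For $a\in\mathbb C[S_n]$ define
$$|a|=\max_{i\ne j}\operatorname{cost}\{e_{ij}a\}.$$
Applying (2) in a copy of $S_7$ shows that $|1|$ and $|\tau|$ are $O(1)$. For distinct $i,j,k$,
$$[\{e_{ik}a\},\{e_{kj}b\}]=\{e_{ij}ab\}.$$
Thus $|a+b|\le|a|+|b|$ and $|ab|\le2|a|+2|b|$. Repeated bisection gives
$$|a_1\cdots a_N|\le4N^2\max_j|a_j|.\tag{5}$$
This is the commutator technique of Ben-Or and Cleve [BC]. In particular, permutations have $|\sigma|=O(d^2)$. The Jucys–Murphy elements $J_k=\sum_{j<k}(jk)$, for $k\le n$, have $|J_k|=O(d)$.

**Lemma 5.4.** *The images of elements of $\mathfrak s$ of cost $O(d^2)$ span $\mathfrak s_\lambda$.*

*Proof.* Every coset in $S_d/S_n$ has a representative $u$ supported on a set of ten letters that includes the last five. So $Ae_1$ is spanned by the elements $ue_1\sigma$ with $\sigma\in S_n$.

Write $1-e_1=f_2+f_3$, where $f_3=e_2+e_2^*$. For $j=2,3$, the idempotent $f_j$ is orthogonal to $e_1$, $e_j$ and $e_j^*$. Put $x=e_{j1}\sigma$ and $x'=f_jue_{1j}$. Then $x'^2=0$, so $\{x'\}$ has cost $O(1)$ by (2) in a copy of $S_{10}$.

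We also have $xx'=x'^*x=xx'^*=0$. Hence
$$[\{x'\},\{x\}]=\{[x'-x'^*,x]\}=\{f_jue_1\sigma\}.$$
So $\{(1-e_1)Ae_1\}$ is spanned by elements of cost $O(d^2)$. Reversing all products gives the same statement for $\{e_1A(1-e_1)\}$.

The images of these two spaces are the nilradicals $\mathfrak n^\mp$ of opposite proper parabolic subalgebras of $\mathfrak s_\lambda$. The relevant grading is by $e_1$ if $\lambda\ne\lambda'$, and by $e_1-e_1^*$ if $\lambda=\lambda'$. The space $\mathfrak n^-+[\mathfrak n^-,\mathfrak n^+]+\mathfrak n^+$ is a nonzero ideal of the simple algebra $\mathfrak s_\lambda$, so it equals $\mathfrak s_\lambda$. ∎

### 5.3. Maps of large rank

The next lemma averages orthogonal projectors, in the spirit of [LZ].

**Lemma 5.5.** *Let $M$ be an irreducible $S_k$-module with $k\le d$. Let $K\subset M$ be a subspace and $M\to Q$ a quotient.*

*(a) Some permutation induces a map $K\to Q$ of rank at least $\dim K\dim Q/\dim M$.*

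*(b) If $|\dim K-\dim Q|\ge\dim M/(4d)$, then some linear combination of $O(d^3)$ permutations induces a map of maximal rank.*

*Proof.* Use an invariant Hermitian form, and identify $Q$ with the orthogonal complement of the kernel of $M\to Q$. Let $p_K,p_Q$ be the orthogonal projectors. By Schur's lemma, the average of $\operatorname{tr}(p_Q\sigma p_K\sigma^{-1})$ is $\dim K\dim Q/\dim M$. This trace is the squared Hilbert–Schmidt norm of the contraction $p_Q\sigma p_K$, so it is at most the rank. This proves (a).

For (b), let $K_0$ and $Q_0$ be the kernel and cokernel of a given combination. One of them has dimension at least $\dim M/(4d)$. Apply (a) to $K_0,Q_0$ and add a small multiple of the resulting permutation. This multiplies $\min(\dim K_0,\dim Q_0)$ by at most $1-1/(4d)$. Repeat $O(d\log d!)$ times. ∎

Let $M$ be an irreducible $S_n$-module. Choose a chain $M=M_n\supset\dots\supset M_1$ with $M_k$ an irreducible $S_k$-module, and put $w_k=\dim M_k$. Then $w_1=1$, and $w_k\le dw_{k-1}$ by Frobenius reciprocity.

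The element $J_k$ acts on the $S_{k-1}$-constituents of $M_k$ by distinct integers in $(-d,d)$. So the orthogonal projector $M\to M_k$ is induced by an element $\pi_k$ that is a product of $O(d^2)$ factors, each linear in some $J_j$. By (5), $|\pi_k|=O(d^5)$.

**Lemma 5.6.** *If $K\subset M$ has dimension at least $2w_l$, then $\pi_laK=M_l$ for some $a$ with $|a|=O(d^7)$. If a quotient $M\to Q$ has dimension at least $2w_l$, then the composite $M_l\xrightarrow{\,b\,}M\to Q$ is injective for some $b$ with $|b|=O(d^7)$.*

*Proof.* Suppose $K\subset M_k$ and $w_{k-1}\ge2\dim K$. Then $w_{k-1}-\dim K\ge w_k/(2d)$. By Lemma 5.5(b), a combination of $O(d^3)$ permutations followed by $\pi_{k-1}$ embeds $K$ in $M_{k-1}$.

Start at $k=n$ and repeat this for as long as possible. We end with $K$ embedded in some $M_k$ with $w_k\le2d\dim K$. Then $k>l$ and $\dim K-w_l\ge w_k/(4d)$. One more application of Lemma 5.5(b) maps $K$ onto $M_l$.

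The resulting element $a$ has $O(d)$ factors of size $O(d^5)$, so (5) gives the bound. The second statement follows by taking Hermitian adjoints, which preserves the form of this product. ∎

### 5.4. Proof of Lemma 5.3

Put $\delta'=\delta/d^5$. If $\delta'<122$, rank one suffices and Lemma 5.4 applies. So assume $\delta'\ge122$.

*Isolating one constituent.* Let $\eta$ be the partition of $n$ whose column lengths are those of the skew shape $\lambda/\theta$, sorted. By the Littlewood–Richardson rule, $V_\eta\otimes V_\theta$ occurs exactly once in $V$. Put $M=V_\eta$, and note that $\dim V\le d^5\dim M$.

A partition of size at most $d$ has $O(\sqrt d)$ corners. So $V_\lambda\oplus V_{\lambda'}$ has $O(d^{5/2})$ constituents under $S_n$. For transcendental $c$, the central element $\prod_{k\le n}(c+J_k)$ separates the irreducible representations of $S_n$, and it has size $O(d^3)$.

Lagrange interpolation and (5) now give a central $\omega\in\mathbb C[S_n]$ with $|\omega|=O(d^8)$ that is $1$ on $V_\eta$ and $0$ on the other constituents. The spaces $e_1\omega V$ and $e_2\omega V$ are copies of $M$, identified by $e_{12}$.

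*General position.* By Lemma 5.5(a), each of the following open conditions holds for some permutation $h$:

- $\dim e_2\omega hK\ge\delta'$.
- The map $h^{-1}e_1\omega V\to Q$ has rank at least $\delta'$.

All permutations lie in one irreducible family of products of $\binom d2$ gates, obtained from a reduced word for the longest permutation. A general $h$ in this family satisfies both conditions. Conjugation by $h$ costs $O(d^2)$, so we may assume that both hold with $h=1$.

*Construction of $X$.* Choose $l$ maximal with $122w_l\le\delta'$. Since $\delta'\le w_n$, we have $l<n$. Hence $w_l\ge\delta'/(122d)$.

By Lemma 5.6, choose $b$ that maps $M_l\subset e_1\omega V$ injectively to $Q$. Put $p=e_1\omega b\pi_l$. The rank of $p^*$ on $V$ equals the rank of $p$ on $V_{\lambda'}$. This is at most $120w_l$, because $V_\eta$ has multiplicity at most $5!$ in $V_{\lambda'}$.

Therefore $K_1=K\cap\ker p^*$ satisfies
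$$\dim e_2\omega K_1\ge\delta'-120w_l\ge2w_l .$$
By Lemma 5.6, choose $a$ with $\pi_la\,e_2\omega K_1=M_l$. Set
$$x=p\,e_{12}\,a=e_{12}\,\omega b\pi_la,\qquad X=\{x\}.$$
The cost of $X$ is $O(d^8)$ by (5). Since $x^*=(e_{12}a)^*p^*$ kills $K_1$, the elements $X$ and $x$ agree on $K_1$. The map $x:K_1\to Q$ has rank $w_l\ge\delta/(122d^6)$. ∎

## 6. Proof of Theorem A

Let $L$ be as in Proposition 5.1. We show that $m=g+d-1\ge2LD^2$ suffices, which gives both bounds.

Let $0\le a<D$ be the residue of $m$ modulo $D$. Then
$$m=a(1+2LD)+kD\qquad\text{with }k\ge1 .$$
Choose distinct points $p_0,\dots,p_a\in\mathbb P^1$. Place the loop $z^{k\zeta}$ at $p_0$. For $j\ge1$, place $h_jz^{P+2L\zeta}$ at $p_j$, where $B^{-1}h_jB$ is a product of $L$ gates to be chosen. By Corollary 4.4, these loops are attainable with total weight $m$.

Put $V=V_\lambda$ and $U=\ker(P|V)$. Up to twist, the associated vector bundle is $\mathcal F_a$, where
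$$\mathcal F_j=\{v\in V\otimes\mathcal O_{\mathbb P^1}:\ v(p_i)\in h_iU\text{ for }1\le i\le j\}.$$
We choose the $h_j$ so that $\mathcal F_a$ is balanced.

*Case $\lambda\ne\lambda'$.* Suppose inductively that the summands of $\mathcal F_{j-1}$ have degrees in $\{e,e+1\}$. Let $W\subset V$ be the fibre at $p_j$ of the sum of the summands of degree $e+1$. Apply Proposition 5.1(a) to $B^{-1}U$ and $B^{-1}W$. It gives $h_j$ such that $W\to V/h_jU$ is injective or surjective.

The kernel and cokernel of this map are $H^0(\mathcal F_j(-e-1))$ and $H^1(\mathcal F_j(-e-1))$. Since $\mathcal F_{j-1}(-p_j)\subset\mathcal F_j\subset\mathcal F_{j-1}$, the degrees in $\mathcal F_j$ lie in $\{e-1,e,e+1\}$. Injectivity excludes $e+1$ and surjectivity excludes $e-1$. So $\mathcal F_j$ is balanced.

*Case $\lambda=\lambda'$.* Since $B$ normalizes $\mathfrak s_\lambda$, it is a similitude of the form. So $B^{-1}U$ is Lagrangian. Proposition 5.1(b) gives an allowed $h$ with $V=U\oplus hU$. Let the $h_j$ alternate between $1$ and $h$. Then
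$$\mathcal F_a\cong\big(U\otimes\mathcal O(-\lfloor a/2\rfloor)\big)\oplus\big(hU\otimes\mathcal O(-\lceil a/2\rceil)\big),$$
which is balanced.

In both cases, Lemma 3.2 and semicontinuity give a connected cover of weight $m$ with $E_\lambda$ balanced. Balancedness is Zariski open and the Hurwitz space is irreducible, so the general cover has the same property. The partitions $(d-i-1,2,1^{i-1})$ are not hooks, so (1) gives the conjecture. ∎

## 7. Proofs of Theorem B and Corollary C

### 7.1. Hecke modifications

Put $k=2\dim G$ and $\nu=P+k\zeta$. Let $\mathcal Q$ be a $G$-bundle on $Y$, let $p\in Y$, and let $h\in\mathcal Q_p$. Extend $h$ to a local section $h(z)$, where $z$ is a coordinate centred at $p$.

The *modification of type $\pm\nu$* at $(p,h)$ agrees with $\mathcal Q$ away from $p$ and has $h(z)z^{\pm\nu}$ as a local section at $p$. By (4), it does not depend on the choices. A modification of one sign is undone by one of the opposite sign.

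Let $M_N^\pm(\mathcal Q)$ be the smooth irreducible variety of $N$-tuples $(p_i,h_i)$ with distinct $p_i$. Modification defines a map $M_N^\pm(\mathcal Q)\to\operatorname{Bun}_G(Y)$.

**Lemma 7.1.** *For $N\ge h^1(\operatorname{ad}\mathcal Q)$, this map is smooth at a general tuple. It is also smooth at every longer tuple containing that one, even with the additional points $p_i$ held fixed.*

*Proof.* Let $\mathcal Q'$ be the modified bundle. By Serre duality, a functional on $H^1(\operatorname{ad}\mathcal Q')$ is a section $\phi$ of $(\operatorname{ad}\mathcal Q')^\vee\otimes K_Y$. As a section of $(\operatorname{ad}\mathcal Q)^\vee\otimes K_Y$, it has at most simple poles at the $p_i$, since $\operatorname{ad}\nu$ has eigenvalues $0,\pm1$.

Work in the trivialization $h_i(z)$. Varying $h_i$ gives all constant cocycles in $\mathfrak g$, and varying $p_i$ gives the cocycle $\mp\nu/z$. If $\phi$ annihilates the constant cocycles, it has no pole at $p_i$. If it also annihilates $\nu/z$, then
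$$\langle\phi(p_i),\operatorname{Ad}(h_i)\nu\rangle=0.\tag{6}$$

The conjugates of $\nu$ span an ideal of $\mathfrak g$ containing every $P_\tau+k\zeta$. Summing over $\tau$ shows that this ideal contains $\zeta$, so it equals $\mathfrak g$. Hence condition (6) at a general $(p_i,h_i)$ cuts down any given nonzero space of sections. So $h^1(\operatorname{ad}\mathcal Q)$ general conditions force $\phi=0$. ∎

### 7.2. Proof of Theorem B

Compare a large circle with small circles around the singular points of $\Phi(az+b)\Phi(b)^{-1}$. This gives $[\zeta]=D[P]$ in $\pi_1(G)$.

Let $\mathcal Q_0$ be the trivial bundle. Choose $N_1>h^1(\operatorname{ad}\mathcal Q_0)$ and $N_2\ge h^1(\operatorname{ad}\mathcal P)$ so that $N=N_1+N_2$ is congruent to $m$ modulo $D$. Define $n_0$ by $m+n_0D=N(1+kD)$.

*Step 1: reach $\mathcal P(n_0)$ by modifications.* The varieties $M_{N_1}^+(\mathcal Q_0)$ and $M_{N_2}^-(\mathcal P(n_0))$ map to the same irreducible component of $\operatorname{Bun}_G(Y)$. Both maps are dominant by Lemma 7.1. So we can choose general tuples in each that give the same bundle, with the second tuple avoiding $y$.

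Since $N_1>h^1(\operatorname{ad}\mathcal Q_0)$, the first map stays smooth when any one $p_i$ is held fixed. Hence each $p_i$ is nonconstant on its fibre near the chosen tuple. Moving within the fibre, we make the first tuple avoid $y$ and the points of the second tuple.

Now undo the second modification. This expresses $\mathcal P(n_0)$ as a modification of $\mathcal Q_0$ of type $\nu$ at $N$ distinct points $p_i\ne y$, with loops $h_i(z-p_i)^\nu$. By Lemma 7.1, varying the $(p_i,h_i)$ gives a surjective Kodaira–Spencer map.

*Step 2: approximate by covers.* The elements $T(a,b)$ form an irreducible family containing $1$. They generate $G$ by Proposition 4.1(d). So products of $\dim G$ of them are dense in $G$, even if we use only pairs $(a,b)$ for which the points $p_\tau$ of Lemma 4.2 are distinct.

By generic smoothness, a dense open subset of $G$ is attained at points where the product map is a submersion. Every element of $G$ is a product of two elements of this subset. Therefore the map
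$$\psi=T(a_1,b_1)\cdots T(a_k,b_k)$$
attains each $h_i$ at a point $s_i$ where it is a submersion.

Fix $n>n_0$. Let $(p_i,s_i)_{i\le N}$ vary in a small polydisc $S$. Use the loops $\psi(s_i)(z-p_i)^\nu$, together with $z^{(n-n_0)\zeta}$ at $y$. The central bundle is $\mathcal P(n)$. Lemma 3.1 gives a holomorphic map
$$\xi:S\to H^1(\operatorname{ad}\mathcal P)$$
that vanishes at the centre and is a submersion there.

By Lemma 4.2, Remark 4.3 and Lemma 3.2, this family of loops is a uniform limit of holomorphic families coming from connected covers. Their weight is
$$N(1+kD)+(n-n_0)D=m+nD .$$
The corresponding maps $\tilde\xi$ converge uniformly to $\xi$. By the inverse function theorem, a sufficiently close $\tilde\xi$ has a zero at which it is a submersion. The cover at that zero has the required properties. ∎

### 7.3. Proof of Corollary C

We begin with a lifting observation. Let $\bar G$ be a product of some of the simple factors of the adjoint group of $G$. A $\bar G$-bundle whose degree is the image of $m[P]$ is given by a loop $z^{mP}\gamma_0$ with $\gamma_0$ null-homotopic. The loop $\gamma_0$ lifts to the simply connected cover of $\bar G$, which maps to $G$. So the bundle lifts to a $G$-bundle of degree $m[P]$.

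**Part 1.** By Marin's theorem we may take $\bar G=\prod_{\lambda\in\Lambda}PGL(V_\lambda)$. The congruences say that the $\bar G$-bundle defined by the $F_\lambda^\vee$ has the required degree. Lift it and apply Theorem B.

**Part 2.** Here $d\mid m$, so the slope $(j+1)m/d$ of $N_j$ is an integer for $1\le j\le d-3$. Fix a residue of $m$ modulo $D$, and use Theorem A to choose a cover with every $N_j$ balanced.

By Grothendieck's theorem, its $G$-bundle is given by a cocharacter of a maximal torus. This cocharacter acts by scalars on the representation belonging to each $N_j$. Add to it a coroot of the simple factor belonging to $(d-i-1,2,1^{i-1})$.

The degree is unchanged. The conjugate partition belongs to $N_{d-2-i}$, so exactly $N_i$ and $N_{d-2-i}$ become unbalanced. Apply Theorem B for each of the finitely many residues.

**Part 3.** Let $\bar G$ be the adjoint group, and let $\tilde K$ be the simply connected cover of its compact form. Some two elements of $\tilde K$ generate a dense subgroup, and every element of $\tilde K$ is a commutator. Since $g(Y)\ge2$, there are therefore flat unitary $\bar G$-bundles of every degree with Zariski dense holonomy.

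Lift one of the appropriate degree to $G$. Each $V_\lambda$ is irreducible under $G$, so its associated bundle is stable by the Narasimhan–Seshadri theorem [NS]. Apply Theorem B for each residue of $m$ modulo $D$. Stability is open and the Hurwitz space is irreducible [GK], so the general $E_\lambda$ is stable.

It remains to check that $N_i\cong E_\lambda$ over any $Y$, where $\lambda=(d-i-1,2,1^{i-1})$. The Koszul complex realizes $N_i$ as a saturated subsheaf of $E^{\otimes(i+1)}$. Away from the branch points, it is the flat subbundle given by the syzygies of the $d$ standard points in $\mathbb P^{d-2}$. These syzygies form a copy of $V_\lambda$, by a result of Wilson (see [CVZ, §1]).

At a branch point with inertia $\tau$, the bundle $E_\lambda$ is spanned by $\ker P_\tau$ and $w^{-1}\operatorname{im}P_\tau$. Both lie in $E^{\otimes(i+1)}$, so $E_\lambda\subset N_i$. The colength is the same at every simple branch point of every degree $d$ cover, because the local model is the same. It is zero over $\mathbb P^1$ by (1), so it is always zero. ∎
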